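\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Exact vortex crystals]{On exact many-body ground states and the vortex lattices of Abrikosov and Mueller--Ho}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex lattices of a rapidly rotating Bose gas are usually found by minimizing a theta function, or the Mueller--Ho sum of two theta functions. This presupposes that the gas is condensed and that its vortices are periodic. We prove both properties for the quantum many-body problem in the lowest Landau level, in infinite volume and at fixed filling factor, for explicit pair interactions. For the Haldane pseudopotential of relative angular momentum $4$, and for a smooth radial potential with Gaussian decay, every ergodic ground state with more than four particles per flux quantum is a pure condensate with a triangular vortex lattice, averaged over translations. On a torus we determine the zero-energy space whenever there are more particles than flux quanta. For two species we obtain all five Mueller--Ho structures as exact ground states; the two triangular ones and the square one come from rotation invariant interactions. The contact interaction is treated only as a weak perturbation.
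\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

Let $\Lambda\subset\C$ be a lattice of covolume $\pi$, let $\delta\in\C$, and put
\begin{equation}\label{theta}
\theta(\Lambda)=\sum_{\lambda\in\Lambda}e^{-|\lambda|^2},\qquad
\mathcal J(\Lambda,\delta)=\sum_{\lambda\in\Lambda}e^{-|\lambda|^2}\cos\big(2\Im(\bar\lambda\delta)\big).
\end{equation}
The first sum is the Abrikosov energy of a condensate with vortices on $\Lambda$ \cite{Abr,ABN}. By Montgomery's theorem \cite{Mon} it is smallest for the triangular lattice $\Lambda_0$. For two condensates whose lattices differ by the shift $\delta$, Mueller and Ho \cite{MH} derived the energy $\theta+\alpha\mathcal J$ and conjectured its minimizers. Luo and Wei found them for the centered shift in \cite{LW1}, and recently for all shifts in \cite{LW2}.

Two assumptions lead from the Bose gas to \eqref{theta}: all particles occupy one wave function, and its zeros form a lattice. For one component, the second assumption has been removed by Di Fratta--Slastikov \cite{DS} and by Cheng \cite{Che}, on the basis of the Fourier certificate of \cite{OAI}. These works keep the first assumption, which has been justified when the number of particles per vortex tends to infinity (Lieb--Seiringer--Yngvason \cite{LSY}).

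In the thermodynamic limit that number, the filling factor $\nu$, stays fixed. Numerical and heuristic work predicts quantum Hall liquids for small $\nu$ and a vortex crystal for large $\nu$ (Cooper--Wilkin--Gunn \cite{CWG}, Sinova--Hanna--MacDonald \cite{SHM}). Periodicity is known for Laughlin states on thin cylinders \cite{JLS}. In the plane we know of no proof that a vortex crystal forms at fixed $\nu$, for any translation invariant interaction. See Blanc--Lewin \cite{BL} for the crystallization problem in general.

In this paper we give such a proof for a class of pair interactions. Neither condensation nor periodicity is assumed.

A particle in the lowest Landau level is described by an entire function in $L^2(\C,\mu)$, where $d\mu=\pi^{-1}e^{-|z|^2}d^2z$. There is one flux quantum per area $\pi$, and $\nu$ is the mean number of particles in that area. Let $P_m$ be Haldane's pseudopotential \cite{Hal}, the sum over pairs of the projections onto functions of the form $(z_i-z_j)^mF(z_i+z_j)$. A radial pair potential $V$ acts on bosons in the lowest Landau level as
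\begin{equation}\label{H}
H=\sum_{m\ \mathrm{even}}v_mP_m,\qquad v_m=\frac1{m!}\int_0^\infty V(\sqrt{2t})\,t^me^{-t}\,dt .
\end{equation}
The contact interaction is $P_0$. We consider Hamiltonians $H=\sum v_mP_m$ with exponentially decaying coefficients such that, for even $m$,
\begin{equation}\label{v}
v_4>0,\qquad v_m\ge0,\qquad v_m=0\quad\hbox{unless}\quad m\equiv4\pmod 6 .
\end{equation}
One example is $H=P_4$. Another is the smooth potential
\begin{equation}\label{V}
V(r)=e^{-3r^2/2}+2e^{-r^2/2}\cos\big(\sqrt3\,r^2+\tfrac\pi3\big),
\end{equation}
for which \eqref{H} gives $v_m=4^{-m-1}\big(1+2\cos\frac{(m+2)\pi}3\big)$.

Let $\psi_{\Lambda,q}$ be the entire function, unique up to a phase, with simple zeros on $q+\Lambda$ for which $|\psi_{\Lambda,q}|^2e^{-|z|^2}$ is $\Lambda$-periodic with mean one. For an entire function $f$, let $\omega[f]$ be the pure condensate with wave function $f$. Its density matrix in a bounded region $D$ is
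\[
e^{-\int_D|f|^2d\mu}\sum_{n\ge0}\frac1{n!}\,|f^{\otimes n}\rangle\langle f^{\otimes n}| .
\]
With $dq$ the uniform probability measure, the vortex crystal of filling $\nu$ is
\[
\omega_{\Lambda}^{\nu}=\int_{\C/\Lambda}\omega[\sqrt\nu\,\psi_{\Lambda,q}]\,dq .
\]
A \emph{ground state} is a translation invariant state of the infinite system with the least energy per unit area at its filling. Precise definitions are in Section 3. Our main result is the following.

\begin{theorem}\label{T1}
Assume \eqref{v} and let $\nu>4$. The ergodic ground states of $H$ with filling $\nu$ are exactly the states $\omega^\nu_\Lambda$, where $\Lambda$ is a triangular lattice of covolume $\pi$ with arbitrary orientation.
\end{theorem}

\begin{remark}
Thus translation and rotation symmetry are both broken, and each periodic component is completely condensed. By the Fourier expansion of $|\psi_{\Lambda,q}|^2e^{-|z|^2}$ (see \cite{MH,ABN}), the pair density at separation $x$ is $(\nu/\pi)^2\mathcal J(\Lambda,x)$, which is periodic and nonconstant. A general ground state is a mixture of ergodic ones, whose fillings may differ. If its mean filling is $\nu$, at least the fraction $1-4/\nu$ of its particles belongs to crystalline components.
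\end{remark}

In finite volume we get a better threshold. Let $\Gamma$ be a lattice of covolume $\pi N_\phi$ with $N_\phi\in\mathbb N$, and impose any magnetic periodic boundary conditions on $\C/\Gamma$. Let $t(\Gamma)$ be the number of triangular lattices of covolume $\pi$ that contain $\Gamma$.

\begin{theorem}\label{T2}
Assume \eqref{v} and let $N>N_\phi$. For $N$ bosons on $\C/\Gamma$, the kernel of the nonnegative operator $H$ has dimension $t(\Gamma)N_\phi$. A basis consists of the condensates $\psi_{\Lambda,q}^{\otimes N}$, where $\Lambda\supset\Gamma$ is triangular of covolume $\pi$ and $\psi_{\Lambda,q}$ satisfies the boundary conditions.
\end{theorem}

\begin{remark}
For $H=P_4$ some lower bound on the filling is necessary. If $N\le N_\phi/6$, the Laughlin states that vanish to sixth order when two particles meet have zero energy on every torus \cite{HR}. So the liquid zero modes disappear at a filling between $1/6$ and $1$.
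\end{remark}

The crystal is still selected if a weak contact repulsion is added and the thermodynamic limit is taken first. The repulsion also excludes mixtures of different densities.

\begin{theorem}\label{T3}
Assume \eqref{v} and let $\nu>8$. Let $\omega_\varepsilon$ be a ground state of $H+\varepsilon P_0$ with filling $\nu$. Every sequence $\varepsilon\downarrow0$ has a subsequence along which $\omega_\varepsilon$ converges, in trace norm in each bounded region, to a mixture of the triangular crystals $\omega_\Lambda^\nu$ over their orientation.
\end{theorem}

\begin{remark}
Condition \eqref{v} is a special choice of interaction, as is the condition on the Fourier transform in S\"ut\H o's classical crystals \cite{Sut}. We do not prove long-range order for the contact interaction itself, nor for $H+\varepsilon P_0$ at fixed $\varepsilon>0$. We do not claim that the thresholds are sharp. Bosons with a tunable coefficient $v_4$ were studied numerically at filling $1/2$ in \cite{Gra}.
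\end{remark}

\section{Applications to the Mueller--Ho lattices}

The Mueller--Ho diagram has five phases \cite{MH,LW1,LW2}. For $\alpha<0$ the two lattices are triangular and coincide. As $\alpha$ increases from $0$ to $1$ they are first triangular, with $\delta$ the center of a triangle. They then become rhombic, square and rectangular, with $\delta$ the center of the cell.

We consider two species $a,b$ of bosons, with fillings $\nu_a,\nu_b$ and pseudopotentials $P_m^{aa}$, $P_m^{bb}$, $P_m^{ab}$. Put $\omega[f,g]=\omega[f]\otimes\omega[g]$ and
\[
\omega_{\Lambda,\delta}=\int_{\C/\Lambda}\omega[\sqrt{\nu_a}\,\psi_{\Lambda,q},\sqrt{\nu_b}\,\psi_{\Lambda,q+\delta}]\,dq .
\]

\begin{theorem}\label{T4}
Let $\nu_a,\nu_b>4$. For each of the following interactions, the ergodic ground states are exactly the listed states $\omega_{\Lambda,\delta}$, where $\Lambda$ has covolume $\pi$ and arbitrary orientation.
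\begin{itemize}
\item[(1)] $P_4^{aa}+P_4^{bb}+P_1^{ab}$: the lattice is triangular and $\delta=0$.
\item[(2)] $P_4^{aa}+P_4^{bb}+P_2^{ab}$: the lattice is triangular and $\delta$ is the center of a triangle.
\item[(3)] $P_2^{ab}+P_3^{ab}$: the lattice is square and $\delta$ is the center of a square.
\end{itemize}
In addition:
\begin{itemize}
\item[(4)] Let $\Lambda$ be any lattice of covolume $\pi$, and let $2\delta\in\Lambda$, $\delta\notin\Lambda$. Then $\omega_{\Lambda,\delta}$ is the only ergodic ground state of the translation invariant pair interaction \eqref{aniso}, which involves only relative angular momenta at most $6$.
\end{itemize}
\end{theorem}

\begin{remark}
In (3) particles of the same species do not interact, yet both species condense and crystallize. Part (4) covers the rhombic and rectangular phases, with an interaction that is not rotation invariant.
\end{remark}

The starting point is a classical fact: the Weierstrass function $\sigma$ of a triangular lattice solves the Hirota bilinear equation $ff''''-4f'f'''+3f''^2=0$ (see \cite{EE}). A state has zero energy for $P_4$ exactly when its annihilation field satisfies this equation on the state. The classical equation is solved by dividing by $f$, which is not allowed for the field; the Laughlin states show that the conclusion can then fail. We prove that at high density one may divide expressions of bounded degree. We then derive the whole Weierstrass addition formula using only such expressions.

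The paper is arranged as follows. Section 3 fixes the notation. Section 4 contains the division lemma. In Section 5 we derive the addition formula, and in Section 6 we show that it forces condensation. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Section 7, and Theorem \ref{T4} in Section 8.

\section{Some preliminaries}

\subsection{Lattice functions}
We use standard properties of $\sigma,\zeta,\wp$ from \cite[Chapter XX]{WW}. The magnetic translations are
\begin{equation}\label{mag}
(T_wf)(z)=e^{-\bar wz-|w|^2/2}f(z+w),\qquad T_wT_{w'}=e^{2i\Im(\bar ww')}T_{w'}T_w .
\end{equation}
For a lattice $\Lambda$ of covolume $A$, Legendre's relation gives a number $s=s(\Lambda)$ with
\begin{equation}\label{leg}
\zeta(z+\lambda)-\zeta(z)=s\lambda+\pi\bar\lambda/A\qquad(\lambda\in\Lambda).
\end{equation}
By symmetry $s=0$ for triangular and square lattices. If $A=\pi$, then $\psi_{\Lambda,0}$ is a multiple of $e^{-sz^2/2}\sigma(z)$ and $\psi_{\Lambda,q}=T_{-q}\psi_{\Lambda,0}$. With a sign depending only on $\lambda$,
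\begin{equation}\label{bloch}
T_\lambda\psi_{\Lambda,q}=\pm e^{-2i\Im(\bar\lambda q)}\psi_{\Lambda,q}\qquad(\lambda\in\Lambda).
\end{equation}
As $q$ runs over $\C/\Lambda$, the exponential runs once over the unitary characters of $\Lambda$. Hence an entire joint eigenfunction of the $T_\lambda$ with unimodular eigenvalues is a multiple of one $\psi_{\Lambda,q}$: the quotient is elliptic with at most one simple pole per cell.

For entire $f,g$ we define $h_m=h_m[f]$ and $k_m=k_m[f,g]$ by
\[
f(z+u)f(z-u)=\sum_{m\ \mathrm{even}}h_m(z)u^m,\qquad f(z+u)g(z-u)=\sum_{m\ge0}k_m(z)u^m .
\]
They are covariant:
\begin{equation}\label{cov}
h_m[f](w)=e^{|w|^2}h_m[T_wf](0),\qquad k_m[f,g](w)=e^{|w|^2}k_m[T_wf,T_wg](0).
\end{equation}
With $p=-(\log f)''$ we have $h_0=f^2$, $h_2=-pf^2$ and
\begin{equation}\label{hp}
\frac{h_4}{f^2}=\frac{p^2}2-\frac{p''}{12},\qquad
\frac{h_6}{f^2}=-\frac{p^3}6+\frac{pp''}{12}-\frac{p''''}{360}.
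\end{equation}

Let $(s,g_2,g_3)\in\C^3$ be arbitrary, zero discriminant included, and let $\psi=e^{-sz^2/2}\sigma(z;g_2,g_3)$. The Weierstrass addition formula reads
\begin{equation}\label{add}
\psi(z+u)\psi(z-u)=\Theta_0(u)h_0[\psi](z)+\Theta_2(u)h_2[\psi](z),
\end{equation}
where
\begin{align*}
\Theta_0&=(\wp+s)\psi^2=\sum\alpha_mu^m=1+O(u^4),\\
\Theta_2&=\psi^2=\sum\beta_mu^m=u^2+O(u^4).
\end{align*}
Equivalently, all the expressions
\[
X_m=h_m-\alpha_mh_0-\beta_mh_2
\]
vanish on $\psi$. Note that $X_0=X_2=0$ identically. If $s=0$, then
\begin{equation}\label{X46}
X_4=h_4-\frac{g_2}{24}h_0,\qquad X_6=h_6-\frac{g_3}{30}h_0+\frac{g_2}{120}h_2 .
\end{equation}
If $s=g_2=0$, then $\Theta_0$ and $u^{-2}\Theta_2$ are series in $u^6$. Therefore
\begin{equation}\label{tri}
h_m[\psi_{\Lambda,q}]\equiv0\quad\hbox{if $\Lambda$ is triangular and }m\equiv4\pmod6 .
\end{equation}

\subsection{States}
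For a bounded open set $D$, let $\mathcal F(D)$ be the bosonic Fock space over $L^2(D,\mu)$, or its tensor square for two species. Let $B_R$ be the disc of radius $R$ about $0$.

\begin{definition}
A \emph{state} $\omega$ is a family of density matrices $\rho_D$ on $\mathcal F(D)$, compatible under partial traces. We require that $\rho_D$ is supported on holomorphic wave functions, that it commutes with the particle numbers $N_a(D),N_b(D)$, and that these have finite second moments. A state is \emph{invariant} if it is preserved by all $T_w$. It is \emph{ergodic} if it is extremal among invariant states.
\end{definition}

Let $\Omega$ be the cyclic vector in the GNS representation of the algebra of bounded local operators. For each $D$ the Hilbert space is $\mathcal F(D)\otimes\mathcal K_D$, and $\Omega$ is a sequence of $\mathcal K_D$-valued holomorphic wave functions on $D$. We write $\tau_w$ for the translation that moves operators from $D$ to $D+w$.

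We use the following standard facts (see \cite[Section 4.3]{BR} and \cite[Chapters 6 and 7]{Rue}).
\begin{itemize}
\item[(E1)] Every invariant state is an integral of ergodic states.
\item[(E2)] Let $\omega$ be ergodic and let $Y$ be bounded, local and number conserving. For every $\lambda\in\C$, the means of $e^{2i\Im(\bar w\lambda)}\tau_wY$ over $w\in B_R$ converge strongly, as $R\to\infty$, to an element of the center of the representation. For $\lambda=0$ the limit is the scalar $\omega(Y)$.
\item[(E3)] In an ergodic state, $N_a(B_R)/R^2\to\nu_a$ in $L^2$, and likewise for $b$.
\end{itemize}
The last two are forms of the mean ergodic theorem. The states $\omega^\nu_\Lambda$ and $\omega_{\Lambda,\delta}$ are ergodic, since each is the average over one orbit of a state that factorizes over disjoint regions.

\subsection{Null fields}
For $z\in D$, the annihilation operator acts on holomorphic $n$-particle functions by $(a(z)\Psi)(z_2,\dots,z_n)=\sqrt n\,\Psi(z,z_2,\dots,z_n)$. We define $b(z)$ in the same way. These operators and their derivatives in $z$ all commute. If $D$ contains the unit disc about $z$, then Cauchy's estimates and \eqref{mag} give, on the $n$-particle space,
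\begin{equation}\label{bound}
\|a^{(j)}(z)\|_{\rm op}\le C_j\sqrt n\,(1+|z|)^je^{|z|^2/2}.
\end{equation}

Let $X$ be a homogeneous polynomial in finitely many values $f^{(j)}(z)$, $g^{(j)}(z)$ at points of $D$. It becomes an operator when $f,g$ are replaced by $a,b$, and $(\tau_wX)[f,g]=X[T_wf,T_wg]$. The number $\|X\|^2=\operatorname{Tr}\rho_DX^*X\in[0,\infty]$ does not depend on $D$. We write $X\approx0$ if it is zero, that is, if $X$ kills every wave function in the range of $\rho_D$. Such \emph{null} polynomials form an ideal. Taylor expansions and analytic continuation can be carried out on each wave function separately.

A \emph{field} $Q(z)$ is a homogeneous polynomial, with constant coefficients, in $a(z)$, $b(z)$ and their derivatives. We write $Q\approx0$ if $Q(z)\approx0$ for all $z$; then also $Q'\approx0$. Identities such as \eqref{hp} apply to fields once denominators are cleared.

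For a disc $D$, let $X^{(n)}$ be $X$ composed with the projection onto the holomorphic functions of exactly $n$ particles in $D$. This is a bounded local operator. Suppose that $\sum_iX_iY_i\approx0$, where the $X_i$ have a common degree and lie in one disc, and the $Y_i$ have a common degree and lie in a disjoint disc. Taking components with fixed particle numbers gives
\begin{equation}\label{trunc}
\sum_iX_i^{(n)}Y_i^{(n')}\Omega=0\qquad\hbox{for all }n,n'.
\end{equation}

In an invariant state $\nu_a=\|a(0)\|^2$. The pair density of species $a$ at separation $x$ is $\pi^{-2}G(x)$, where
\begin{equation}\label{G}
G(2u)=e^{-2|u|^2}\|a(u)a(-u)\|^2 .
\end{equation}
In an ergodic state the mean of $G$ over $B_R$ tends to $\nu_a^2$, as one sees by applying (E3) to $\omega(N_a(B_1)N_a(B_R))$. Expanding in powers of $u$, the energies per flux quantum of $P_m$ and $P_m^{ab}$ are
\begin{equation}\label{energy}
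2^{-m}m!\,\|h_m(0)\|^2\qquad\hbox{and}\qquad 2^{1-m}m!\,\|k_m(0)\|^2 .
\end{equation}
By \eqref{cov} they vanish exactly when $h_m\approx0$ and $k_m\approx0$, respectively.

\section{Division by the annihilation field}

In Sections 4--6 the state $\omega$ is ergodic and has one or two species. The next lemma bounds a density by counting zeros. In this respect it is related to the incompressibility estimates for Laughlin states \cite{LRY}.

\begin{lemma}\label{div}
Let $Q$ be a field of degree $d<\nu_a$. If $aQ\approx0$, then $Q\approx0$.
\end{lemma}

\begin{proof}
Suppose that $Q(z_0)$ is not null. Let $B$ be the unit disc about $z_0$, and choose $n$ such that $\xi=Q(z_0)^{(n)}\Omega\ne0$, with the truncation taken in $B$. Let $D$ be the disc of radius $R+1$ about $z_0$. For a finite configuration $Z$ in $D$ put $F(z;Z)=(Q(z)\Omega)(Z)\in\mathcal K_D$.

The function $F(\cdot\,;Z)$ is holomorphic in $D$. Since $aQ\approx0$, it vanishes at each point $z_j$ of $Z$ of species $a$. For almost every $Z$ these points are distinct and differ from $z_0$. Dividing by a Blaschke product and using subharmonicity, we get Jensen's inequality
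\begin{equation}\label{jensen}
e^{S_R(Z)}\|F(z_0;Z)\|^2\le\frac1{2\pi}\int_0^{2\pi}\|F(z_0+Re^{it};Z)\|^2dt,
\end{equation}
where $S_R(Z)=2\sum_j\log_+(R/|z_j-z_0|)$.

Fix $d<\nu'<\nu_a$. Let $E_R$ be the set of $Z$ that have at most $R^3$ points and satisfy $S_R(Z)\ge\nu'R^2$. The points outside $B$ contribute
\[
2\int_1^RN_a\big((z_0+B_r)\setminus B\big)\frac{dr}r
\]
to $S_R$. By (E3), in the state $\Omega$ this is $(\nu_a+o(1))R^2$ in probability, and the number of points in $D$ is $O(R^2)$ in probability. For an event $E$ outside $B$ we have $\|1_E\xi\|=\|Q(z_0)^{(n)}1_E\Omega\|\le C\|1_E\Omega\|$. Inside $B$ the vector $\xi$ has $n-d$ points, and they contribute a nonnegative amount to $S_R$. Hence $\|1_{E_R}\xi\|\to\|\xi\|$.

Now integrate \eqref{jensen} over $E_R$. On the left, $\xi$ is the component of $Q(z_0)\Omega$ with $n-d$ points in $B$. On the right we use \eqref{bound} with at most $R^3+d$ particles. We obtain
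\[
e^{\nu'R^2}\big(\|\xi\|^2-o(1)\big)\le CR^Ce^{d(R+|z_0|)^2},
\]
which is false for large $R$.
\end{proof}

The second lemma integrates the equation $(X/a^2)'=0$.

\begin{lemma}\label{const}
Let $\nu_a>4$ and let $X$ be a linear combination of the $h_m$. If $aX'-2a'X\approx0$, then $X\approx c\,h_0$ for some $c\in\C$.
\end{lemma}

\begin{proof}
Write
\[
W(z,w)=h_0(w)X(z)-X(w)h_0(z)=\sum_{j\ge1}W_j(w)(z-w)^j .
\]
The $W_j$ are fields of degree $4$. Since $ah_0'=2a'h_0$, the hypothesis gives $a(z)\partial_zW-2a'(z)W\approx0$. If $W_i\approx0$ for $i<j$, the coefficient of $(z-w)^{j-1}$ shows that $jaW_j\approx0$. Lemma \ref{div} then gives $W_j\approx0$. By induction and analyticity, $W(z,w)\approx0$ for all $z,w$.

By Lemma \ref{div} and invariance, $h_0(0)$ is not null. Truncate in $B_1$ and choose $n$ such that $Y=h_0(0)^{(n)}$ has $\omega(Y^*Y)>0$. Put $\tilde Y=X(0)^{(n)}$. By \eqref{cov} and \eqref{trunc}, for $|w|>2$ and every $n'$,
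\[
\tau_w(Y)\,X(0)^{(n')}\Omega=\tau_w(\tilde Y)\,h_0(0)^{(n')}\Omega .
\]
Apply $\tau_w(Y^*)$ and average over $w$. By (E2), $X(0)\approx c\,h_0(0)$ with $c=\omega(Y^*\tilde Y)/\omega(Y^*Y)$. Invariance extends this to every point.
\end{proof}

\section{The addition formula in a zero-energy state}

The usual recursion for the Taylor coefficients in \eqref{add} divides by higher and higher powers of $f$, which Lemma \ref{div} does not allow. We use instead the symmetry of three particles.

\begin{lemma}\label{three}
Let $\nu_a>2$ and fix $(s,g_2,g_3)$. If $X_4\approx0$ and $X_6\approx0$, then $X_m\approx0$ for all $m$. Hence
\begin{equation}\label{qadd}
a(z+u)a(z-u)\approx\Theta_0(u)h_0(z)+\Theta_2(u)h_2(z)\qquad(z,u\in\C).
\end{equation}
\end{lemma}

\begin{proof}
Let $n\ge8$ be even and suppose that $X_m\approx0$ for $m<n$. By Lemma \ref{div} it suffices to prove $aX_n\approx0$.

Fix $z$ and parametrize the plane $\xi_1+\xi_2+\xi_3=0$ by $\xi=(-v+u,-v-u,2v)$. Apply $a(z+\xi_1)a(z+\xi_2)a(z+\xi_3)$ to a wave function in the range of $\rho_D$, and freeze the remaining variables. This gives a germ $\Phi=\sum_m\Phi_m(v)u^m$ that is symmetric in $\xi$. By hypothesis
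\begin{equation}\label{rel}
\Phi_m=\alpha_m\Phi_0+\beta_m\Phi_2\qquad(m<n).
\end{equation}
We must prove the same relation for $m=n$ at $v=0$.

By \eqref{add}, the germs
\[
\prod_{j=1}^3\psi(c+\xi_j)=\psi(c)^3\Big(1-\frac{\wp(c)+s}2\sum\xi_j^2-\frac{\wp'(c)}6\sum\xi_j^3+O(|\xi|^4)\Big)
\]
satisfy \eqref{rel} for all $m$. The functions $1,\wp,\wp'$ are linearly independent, and $1,\sum\xi_j^2,\sum\xi_j^3$ span the symmetric polynomials of degree at most $3$ on our plane. After subtracting a combination of these germs, we may therefore assume $\Phi=O(|\xi|^4)$. It is now enough to show that $\Phi=O(|\xi|^{n+1})$.

Suppose instead that the lowest nonzero homogeneous part $F$ of $\Phi$ has degree $L$, with $4\le L\le n$. Then $\Phi_0$ and $\Phi_2$ are $O(v^{L-2})$. By \eqref{rel}, $F$ has no term $u^mv^{L-m}$ with $4\le m<n$. Thus
\[
F=c_0v^L+c_2v^{L-2}u^2+c_nu^n,\qquad c_n=0\ \hbox{ unless }L=n .
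\]
Put $v=\cos t$ and $u=\sqrt3\sin t$. The $\xi_j$ are then $2\cos(t\mp2\pi/3)$ and $2\cos t$. By symmetry, $F$ has period $2\pi/3$ in $t$.

Let $|k|\le L$ and $k\equiv L\pmod 2$. The $k$-th Fourier coefficient of $\cos^Lt$ is a positive number $\gamma_k$. Differentiating $\cos^Lt$ twice shows that the coefficient of $\cos^{L-2}t\sin^2t$ is $\gamma_k(L-k^2)/(L(L-1))$. For even $L$, the coefficient of $\sin^Lt$ is $(-1)^{k/2}\gamma_k$. Hence
\[
c_0+3c_2\frac{L-k^2}{L(L-1)}+i^k3^{n/2}c_n=0\qquad\hbox{whenever }3\nmid k .
\]
If $c_n=0$, we take $k=2,4$ for even $L$ and $k=1,5$ for odd $L$, and get $c_0=c_2=0$. If $L=n$, the values $k=4,8$ give $c_2=0$, and then $k=2,4$ give $c_0=c_n=0$. So $F=0$, a contradiction.
\end{proof}

By \eqref{hp}, the following field of degree $3$ satisfies
\begin{equation}\label{K}
K:=ah_4'-2a'h_4=-\tfrac1{12}a^3(p'''-12pp').
\end{equation}

\begin{proposition}\label{lattice}
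Let $\nu_a>4$ and $K\approx0$. Then \eqref{qadd} holds with the parameters $(s,g_2,g_3)$ of a lattice $\Lambda$ of covolume $\pi$, and $s(\Lambda)=0$. If $h_4\approx0$, this lattice is triangular.
\end{proposition}

\begin{proof}
\textbf{Step 1: the constants.} By Lemma \ref{const} there is $g_2$ such that $X_4=h_4-g_2h_0/24\approx0$. If $h_4\approx0$ we take $g_2=0$. With $r_m=h_m/a^2$, differentiation of \eqref{hp} gives the identity
\[
30r_6'=r_4'''-18p\,r_4'+6p'r_4 .
\]
Put $r=X_4/a^2$ and $X=h_6+g_2h_2/120$. The identity becomes
\[
30(X/a^2)'=r'''-18p\,r'+6p'r .
\]
After multiplication by $a^5$, each term on the right is a polynomial multiple of $X_4$ or of one of its derivatives. Hence $a^2(aX'-2a'X)\approx0$. Lemma \ref{div}, used in degrees $4$ and $3$, removes the factor $a^2$. Lemma \ref{const} gives $X\approx g_3h_0/30$ for some $g_3$. By \eqref{X46} and Lemma \ref{three}, formula \eqref{qadd} holds with the parameters $(0,g_2,g_3)$.

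\textbf{Step 2: the lattice.} By \eqref{G},
\[
G(2u)=e^{-2|u|^2}\|\Theta_0(u)h_0(0)+\Theta_2(u)h_2(0)\|^2 .
\]
The means of this function over large discs tend to $\nu_a^2\in(0,\infty)$.

Suppose that the discriminant vanishes. If $g_2=g_3=0$, then $G$ is a polynomial times a Gaussian, and its mean is zero. Otherwise $\sigma(u)=c^{-1}e^{c^2u^2/6}\sin cu$ and $\wp(u)=c^2/\sin^2cu-c^2/3$ for some $c\ne0$. Writing $cu=x+iy$, we find
\[
G(2u)=e^{\kappa x^2-\kappa'y^2}P(x,y),\qquad\kappa'>0,
\]
where $P\not\equiv0$ is continuous and $\pi$-periodic in $x$, with $0\le P\le Ce^{4|y|}$. The means tend to $\infty$ if $\kappa>0$, and to $0$ if $\kappa\le0$. All these cases are impossible.

So $g_2,g_3$ are the invariants of a lattice $\Lambda$, of some covolume $A$. By \eqref{leg} and the quasi-periodicity of $\sigma$,
\[
G(2u)=P(u)\exp\Big(2\Re\big(s(\Lambda)u^2\big)+2\big(\tfrac\pi A-1\big)|u|^2\Big),
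\]
where $P\not\equiv0$ is continuous, nonnegative and $\Lambda$-periodic. If the quadratic form in the exponent is positive somewhere, the means diverge. If it is nonpositive and not identically zero, they tend to zero. So it vanishes, which gives $A=\pi$ and $s(\Lambda)=0$. Finally, a lattice with $g_2=0$ is triangular.
\end{proof}

\section{Condensation}

\begin{proposition}\label{cond}
Suppose that $\nu_a,\nu_b>0$, and that $a$ and $b$ satisfy \eqref{qadd} with the parameters of lattices $\Lambda$ and $\Lambda'$ of covolume $\pi$. Then there is a probability measure $M$ such that
\[
\omega=\int\omega[\sqrt{\nu_a}\,\psi_{\Lambda,q},\sqrt{\nu_b}\,\psi_{\Lambda',q'}]\,dM(q,q').
\]
The corresponding statement holds for one species.
\end{proposition}

\begin{proof}
\textbf{Step 1: lattice translations act through the center.} For $\lambda\in\Lambda$ let $a_\lambda(x)=\tau_\lambda a(x)=e^{-\bar\lambda x-|\lambda|^2/2}a(x+\lambda)$. By \eqref{bloch}, $\Theta_j(u+\lambda)=e^{2\bar\lambda u+|\lambda|^2}\Theta_j(u)$ for $j=0,2$. So \eqref{qadd} gives $a_\lambda(x)a_{-\lambda}(y)\approx a(x)a(y)$. Replacing $y$ by $w+\lambda$, we get
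\[
a_\lambda(x)a(w)\approx a(x)a_\lambda(w).
\]
Truncate in a disc containing $0$ and $\lambda$. Choose $n$ such that $Y=a(0)^{(n)}$ has $\omega(Y^*Y)>0$, and put $Y_\lambda=a_\lambda(0)^{(n)}$. By \eqref{mag} and \eqref{trunc}, for large $|w|$,
\[
\tau_w(Y)\,a_\lambda(x)\Omega=e^{2i\Im(\bar w\lambda)}\tau_w(Y_\lambda)\,a(x)\Omega .
\]
Apply $\tau_w(Y^*)$ and average. By (E2) there is a number conserving central operator $U_\lambda$ with
\begin{equation}\label{U}
a_\lambda(x)\Omega=U_\lambda\,a(x)\Omega\qquad(x\in\C).
\end{equation}
In the same way we obtain $U'_\lambda$, $\lambda\in\Lambda'$, for the species $b$.

\textbf{Step 2: each species occupies one mode.} The operators $U_\lambda,U'_\lambda$ are normal and commute. Let $E$ be their joint spectral measure, and let $M_0=\langle\Omega,E\Omega\rangle$. For a Borel set $S$, the vector $E(S)\Omega$ has a local density matrix dominated by $\rho_D$. Taking Radon--Nikodym derivatives of these trace-class valued measures, we write $\omega=\int\omega_t\,dM_0(t)$. The $\omega_t$ are states, not necessarily invariant, in which $U_\lambda$ takes a value $t_\lambda$.

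Let $\Omega_t$ be the vector of $\omega_t$. For almost every $t$, the vector-valued entire function $\Phi_t(x)=a(x)\Omega_t$ satisfies $T_\lambda\Phi_t=t_\lambda\Phi_t$. This follows from \eqref{U} on a countable dense set of $x$. By (E3) there is a sequence $R\to\infty$ along which, for almost every $t$,
\begin{equation}\label{lln}
N_a(B_R)/R^2\to\nu_a,\qquad N_b(B_R)/R^2\to\nu_b\qquad\hbox{in }L^1(\omega_t).
\end{equation}
In particular $\|\Phi_t(x)\|^2e^{-|x|^2}$ has the finite positive mean $\nu_a$. A shift by $\lambda$ multiplies this function by $|t_\lambda|^2$, so $|t_\lambda|=1$. By the remark after \eqref{bloch}, $\Phi_t$ is $\psi_{\Lambda,q}$ times a constant vector, for some $q=q(t)$.

The one-body density matrix of species $a$ thus has rank one, so all its particles occupy the mode $\psi_{\Lambda,q}$. Likewise all particles of species $b$ occupy one mode $\psi_{\Lambda',q'}$.

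\textbf{Step 3: the particle numbers.} Since $\omega_t$ commutes with the particle numbers, its density matrix in $D$ is now determined by their joint law. Given the numbers in $B_R\supset D$, the numbers in $D$ are independent binomial variables. For species $a$ the success probability is $(1+o(1))R^{-2}\int_D|\psi_{\Lambda,q}|^2d\mu$, and similarly for $b$. Let $R\to\infty$ and use \eqref{lln}. The numbers in $D$ are then independent Poisson variables, with means $\nu_a\int_D|\psi_{\Lambda,q}|^2d\mu$ and $\nu_b\int_D|\psi_{\Lambda',q'}|^2d\mu$. Hence $\omega_t$ is the asserted condensate.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T1}]
In a condensate $\omega[f]$ we have $\|X\|=|X[f]|$. By \eqref{tri} and \eqref{energy}, the triangular crystals have zero energy at every filling. Since $H\ge0$, the ground states are exactly the invariant states of zero energy.

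In such a state $h_4\approx0$, because $v_4>0$, and so $K\approx0$. If the state is ergodic and $\nu>4$, Propositions \ref{lattice} and \ref{cond} give $\omega=\int\omega[\sqrt\nu\,\psi_{\Lambda,q}]\,dM(q)$ with $\Lambda$ triangular. Averaging over translations gives $\omega=\omega_\Lambda^\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $n=N_\phi$. The one-particle space $\mathcal V$ consists of the entire joint eigenfunctions of the $T_\gamma$, $\gamma\in\Gamma$, with the prescribed unimodular eigenvalues. It has dimension $n$, and each nonzero element has $n$ zeros per cell. On the torus
\[
P_m=\frac{m!}{2^m\pi}\int_{\C/\Gamma}h_m(z)^*h_m(z)\,e^{-2|z|^2}d^2z .
\]
Let $S$ be the ring of polynomials on $\mathcal V$, and let $I$ be the ideal generated by the quadrics $f\mapsto h_4[f](z)$, $z\in\C$. The $N$-boson space is dual to $S_N$, and annihilation is, up to a constant, the transpose of multiplication. So $\dim\ker P_4=\dim(S/I)_N$. Let $Z\subset\mathbb P(\mathcal V)$ be the scheme defined by $I$.

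\textbf{Step 1: the points of $Z$.} Let $f\ne0$ and $h_4[f]=0$. Then $p=-(\log f)''$ is a nonconstant $\Gamma$-elliptic function with $p''=6p^2$. So $p'^2=4p^3-g_3$, and $p=\wp(z-q)$ for a triangular lattice $\Lambda\supset\Gamma$. The zeros of $f$ are simple and fill $q+\Lambda$, so $\Lambda$ has covolume $\pi$. The quotient $f/\psi_{\Lambda,q}$ is entire with periodic modulus, hence constant. By \eqref{bloch}, for each such $\Lambda$ exactly $[\Lambda:\Gamma]=n$ values of $q$ meet the boundary conditions. With \eqref{tri}, this shows that $Z$ has $t(\Gamma)n$ points.

\textbf{Step 2: $Z$ is reduced.} Let $\eta\in\mathcal V$ solve the linearized equation at $f=\psi_{\Lambda,q}$. By \eqref{hp}, $y=(\eta/f)''$ solves $y''=12\wp(z-q)y$. The solutions of this equation are spanned by $\wp'(z-q)$ and $(z-q)\wp'(z-q)+2\wp(z-q)$. Since $y$ is elliptic, it is a multiple of the first. Thus $\eta/f=c\,\zeta(z-q)+c_1z+c_2$. Periodicity and \eqref{leg} give $c\bar\gamma+c_1\gamma=0$ for all $\gamma\in\Gamma$, so $c=c_1=0$. Hence the tangent space of $Z$ at $[f]$ is zero.

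\textbf{Step 3: the dimension in degree $N$.} The following argument is a case of the Macaulay--Lazard bound \cite{Laz}. Since $Z$ is finite, $n-1$ generic quadrics in $I$ have finitely many common zeros in $\mathbb P(\mathcal V)$. They generate a complete intersection ideal $I'$, and $S/I'$ has Hilbert series $(1+x)^{n-1}/(1-x)$.

Choose a linear form $\ell$ that vanishes at none of these zeros. It is not a zero divisor in $S/I'$. The algebra $\mathcal A=S/(I',\ell-1)$ has dimension $2^{n-1}$. The map $(S/I')_d\to\mathcal A$ is injective, and therefore bijective for $d\ge n-1$. Since $N-2\ge n-1$, the image of $I_N=I_2S_{N-2}$ is the whole ideal $I\mathcal A$. So $(S/I)_N\cong\mathcal A/I\mathcal A$, the coordinate ring of $Z$.

By Steps 1 and 2, evaluation at the points of $Z$ is an isomorphism from $(S/I)_N$ onto $\C^{t(\Gamma)n}$. Dually, the condensates $\psi_{\Lambda,q}^{\otimes N}$ form a basis of $\ker P_4$. They lie in $\ker H\subset\ker P_4$ by \eqref{tri}, so the two kernels coincide.
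\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\theta_0=\theta(\Lambda_0)$ and $c(\omega)=\|h_0(0)\|^2=G(0)$. The triangular crystal has $c=\theta_0\nu^2$. Comparing energies, we get $c(\omega_\varepsilon)\le\theta_0\nu^2$, and $\|h_4(0)\|^2=O(\varepsilon)$ in $\omega_\varepsilon$.

We first bound second moments. By the mean value property, $\tau_xa(0)$ acts on holomorphic functions as a fixed multiple of the usual annihilation operator $A_x$ of a unit vector supported in $x+B_1$. The commutation relations, the Cauchy--Schwarz inequality and invariance give
\[
\|A_xA_0\Omega\|^2\le\|A_0^*A_0\Omega\|^2+\|A_0\Omega\|^2=\|A_0^2\Omega\|^2+2\|A_0\Omega\|^2 .
\]
So $G\le c+C\nu$, and the second moments of $N_a(D)$ are bounded uniformly in $\varepsilon$.

Since $\|a(x)\|^2=\nu e^{|x|^2}$, the one-body kernel is $\nu e^{x\bar y}$. On $D$ it is a trace-class operator independent of $\varepsilon$. Hence the $\rho_D$ are supported, up to uniformly small errors, on finitely many modes and particles. They are therefore relatively compact in trace norm. A diagonal subsequence converges to an invariant state $\omega$, which has filling $\nu$ by uniform integrability. Each $\|X\|^2$ is a sum of expectations of bounded positive operators, so it is lower semicontinuous. Thus $h_4\approx0$ in $\omega$, and $c(\omega)\le\theta_0\nu^2$.

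By (E1), $\omega$ is an integral of ergodic states $\omega_t$ with $h_4\approx0$, whose fillings $\nu_t$ have mean $\nu$. If $\nu_t>4$, then $\omega_t$ is a triangular crystal by Theorem \ref{T1} for $P_4$, and $c(\omega_t)=\theta_0\nu_t^2$. If $\nu_t\le4$, then $2\nu\nu_t-\nu^2<0$. In both cases
\[
c(\omega_t)\ge\theta_0(2\nu\nu_t-\nu^2),
\]
with equality only if $\nu_t=\nu$. The right side has mean $\theta_0\nu^2\ge c(\omega)$. So $\nu_t=\nu$ almost surely, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{T4}}

\textbf{Step 1: three identities.} For a pair $(f,g)$ put $\phi=g/f$ and $p=-(\log f)''$. Then $k_0=f^2\phi$, $k_1=-f^2\phi'$, and
\[
L_2:=\frac{2k_2}{f^2}=\phi''-2p\phi,\qquad L_3:=-\frac{6k_3}{f^2}=\phi'''-6p\phi' .
\]
Differentiation gives
\begin{align}
L_2'-L_3&=4p\phi'-2p'\phi,\label{id1}\\
L_2'''-6(pL_2)'-L_3''+2pL_3&=-2(p'''-12pp')\phi.\label{id2}
\end{align}
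Now take $f=\psi_{\Lambda,0}$ and $g=\psi_{\Lambda,\delta}$ with $\delta\notin\Lambda$. Then $p=\wp+s$ and $\phi'/\phi=y+\kappa(\delta)$, where
\[
y(z)=\zeta(z-\delta)-\zeta(z)+\zeta(\delta),\qquad\kappa(\delta)=\bar\delta+s\delta-\zeta(\delta).
\]
The addition theorem $y^2=\wp(z-\delta)+\wp(z)+\wp(\delta)$ gives
\begin{equation}\label{id3}
2k_2/k_0=\wp(\delta)-2s+2\kappa(\delta)y+\kappa(\delta)^2 .
\end{equation}
For $\kappa(\delta)=0$ this is Hermite's solution of the Lam\'e equation.

For part (4) we form $X_4,X_6$ with the parameters of $\Lambda$, and define the energy per flux quantum as
\begin{equation}\label{aniso}
\sum_{m=4,6}\big(\|X_m[a](0)\|^2+\|X_m[b](0)\|^2\big)+\big\|2k_2(0)-(\wp(\delta)-2s)k_0(0)\big\|^2 .
\end{equation}
Each term comes from a positive rank-one operator in the relative coordinate of a pair.

\textbf{Step 2: the listed states have zero energy.} The terms within one species vanish by \eqref{tri} and \eqref{add}. In case (1), $\phi$ is constant, so $k_1=0$.

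By \eqref{leg}, $\kappa$ is odd and $\Lambda$-periodic, so it vanishes at half-periods. With \eqref{id3} this settles case (4).

In cases (2) and (3), $s=0$, and $\delta$ is fixed modulo $\Lambda$ by a rotation $\epsilon$ of $\Lambda$ of order $3$ or $4$. Since $\kappa(\epsilon\delta)=\bar\epsilon\kappa(\delta)$ and $\wp(\epsilon\delta)=\bar\epsilon^2\wp(\delta)$, we get $\kappa(\delta)=\wp(\delta)=0$. Hence $k_2=0$. In case (3), $\phi^2$ is elliptic by \eqref{bloch} and has the same divisor as $\wp$. So $\phi^2$ is a multiple of $p$, and \eqref{id1} gives $k_3=0$.

In every case the ground states are therefore the invariant states of zero energy.

\textbf{Step 3: reduction to condensates.} Let $\omega$ be an ergodic ground state. We check that each species satisfies \eqref{qadd} for a lattice of covolume $\pi$. In cases (1) and (2) this follows from Proposition \ref{lattice}, and both lattices are triangular. In case (4) it follows from Lemma \ref{three}, and both lattices equal the given one.

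In case (3) we multiply \eqref{id2} by $a^5$. Each term on the left becomes a polynomial multiple of $k_2$, of $k_3$, or of one of their derivatives. By \eqref{K} the right side becomes $24abK$. So $abK\approx0$. Lemma \ref{div} for $a$ in degree $4$ gives $bK\approx0$, and the same lemma for $b$ in degree $3$ gives $K\approx0$. The roles of $a$ and $b$ can be exchanged. So Proposition \ref{lattice} applies to both species, and both lattices have $s=0$.

By Proposition \ref{cond}, $\omega$ is a mixture of condensates with wave functions proportional to $f=\psi_{\Lambda,q}$ and $g=\psi_{\Lambda',q'}$. Since the energy is zero, almost every pair $(f,g)$ makes the terms between the species vanish identically.

\textbf{Step 4: identification of the pair.} In case (1), $k_1=0$ means that $g/f$ is constant. So the zeros of $f$ and $g$ coincide.

In case (2), move any zero of $g$ to the origin by a magnetic translation. Then $g$ is a multiple of $z+O(z^7)$, and $k_2=0$ reads $zf''-2f'=O(z^5)$. Hence $f'(0)=f''(0)=0$. The zeros of $f$ are simple, so $f(0)\ne0$ and $p(0)=0$. The zeros of $\wp$ are the centers $\pm\delta$ of the triangles of $\Lambda$. Therefore
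\[
q'+\Lambda'\subset(q+\delta+\Lambda)\cup(q-\delta+\Lambda).
\]
Take $\delta$ of minimal length. Nearest neighbors in $\Lambda'$ are at squared distance $3|\delta|^2$. Squared distances between the two cosets are $|\delta|^2$ times integers congruent to $1$ modulo $3$. So $q'+\Lambda'$ lies in one coset, and it equals that coset because the covolumes agree.

In case (3), translate so that $q=0$. By \eqref{id1}, $\phi^2$ is a nonzero multiple of $\wp$. So $\wp$ has a double zero, which forces $g_3=0$. Thus $\Lambda$ is square and the zero is its center $\delta$. The zeros of $g=f\phi$ form the set $\delta+\Lambda$.

In case (4), put $\delta'=q'-q$. If $\delta'\in\Lambda$, then $k_2/k_0=-p$ is not constant, which is excluded. Otherwise \eqref{id3} gives $\kappa(\delta')=0$ and $\wp(\delta')=\wp(\delta)$, because $y$ is not constant. As $\delta$ is a half-period, $\delta'\equiv\delta$ modulo $\Lambda$.

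Averaging over translations now shows that $\omega$ is a convex combination of the listed states $\omega_{\Lambda,\delta}$, with one $\Lambda$ and at most two values of $\delta$. Since $\omega$ is extremal, it equals one of them. \qed

\end{document}
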